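\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}{Problem}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{Global Solutions with Finitely Many Singular Points for the Focusing Elliptic-Elliptic Davey-Stewartson System at Arbitrary Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
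\maketitle

\begin{abstract}
We study the focusing elliptic-elliptic Davey-Stewartson system and the focusing cubic nonlinear Schr\"odinger equation in the plane, with no restriction on the mass and no symmetry assumption. For every datum of finite variance in $H^{s}(\R^2)$, $s>1/3$, we prove that the solution continues through all of its blowup times, uniquely in Tao's semi-Strichartz class, and is singular at only finitely many points of spacetime. As $t\to\infty$, it splits into a free wave and finitely many clusters, which travel along straight lines and have width $O(\sqrt t)$. Each singular point and each cluster carries at least the mass of the ground state. The proof rests on a virial inequality whose error depends only on the mass, which we obtain from a maximum principle. Since blowup can leave behind radiation of infinite energy, we also introduce a class of rough outgoing waves and show that it is reproduced at every singular time.
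\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The focusing Davey-Stewartson system}
This paper concerns the initial value problem
\begin{equation}\label{eq:DS}
(i\p_t+\Delta)u=-V_uu,\qquad V_u=|u|^2+\gamma\E(|u|^2),\qquad u(0)=u_0,
\end{equation}
on $\R^2$, where $\E=\p_1^2/\Delta$ and $\gamma\in\{0,1\}$. For $\gamma=1$ this is the focusing elliptic-elliptic Davey-Stewartson system (eeDS), normalized as in \cite{Ro}. For $\gamma=0$ it is the focusing cubic NLS. The mass and energy are
\[
M(u)=\int|u|^2dx,\qquad E(u)=\frac12\int|\nabla u|^2dx-U(u),\qquad U(u)=\frac14\int V_u|u|^2dx\ge0,
\]
and the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves both the equation and the mass. A \emph{strong solution} is a solution of the Duhamel equation which lies in $C_tL_x^2\cap L^4_{t,x}$ on compact time intervals. We write $Q$ for a ground state of $\Delta Q-Q+V_QQ=0$. All ground states have the same mass, and below it the dynamics is understood.

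\begin{thm}[Scattering below the ground state; \cite{Do} for $\gamma=0$, \cite{Ro} for $\gamma=1$]\label{thm:below}
For every $M_1<M(Q)$, all maximal strong solutions of mass at most $M_1$ are global and satisfy $\|u\|_{L^4(\R\times\R^2)}\le C(M_1)$.
\end{thm}

At and above $M(Q)$ there are solitons, and there are solutions that blow up in finite time. A global theory at such masses must therefore continue solutions past blowup. We use the notion introduced by Tao \cite{Tao}, in which the mass that collapses is removed.

\begin{mydef}[Semi-Strichartz solution]
A weakly continuous map $u:[0,\infty)\to L^2(\R^2)$ is a \emph{semi-Strichartz solution} of \eqref{eq:DS} if $u(0)=u_0$ and every $t\ge0$ is the left endpoint of an interval $[t,t+\delta]$ on which $u$ is a strong solution.
\end{mydef}

\begin{prob}[Large data problem above the ground state]\label{prob}
Does \eqref{eq:DS} have a semi-Strichartz solution? If so, what is its singular set, and how does it behave as $t\to\infty$?
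\end{prob}

Tao constructed such solutions for the mass-critical NLS in dimensions $d\ge4$. There the nonlinearity of an $L^2$ function is locally integrable, so that weak limits exist at a blowup time. This argument is unavailable in the plane.

For the \emph{first} blowup time $T$ of an $H^1$ solution of the mass-critical NLS, Merle and Rapha\"el \cite{MR} conjectured that the solution converges in $L^2$ away from finitely many points, each of which absorbs mass at least $M(Q)$. They proved this near the ground state mass, and the general case is treated in the recent preprint \cite{MD}. For the eeDS, mass concentration was proved by Richards \cite{Ri}. A theorem on $H^1$ solutions cannot simply be iterated. Already in the stable log-log regime, the limit $u(T)$ belongs to no $L^p$ with $p>2$, and hence to no $H^s$ with $s>0$ \cite{MR}.

Concerning large times, Hassell, Jia, and Wu \cite[Conjecture 1.6]{HJW} formulated a weak soliton resolution conjecture for NLS, which asks for scattering away from finitely many velocities. For radial solutions that are bounded in $H^1$, Liu and Soffer \cite{LS} obtained, for a class of nonlinearities, a decomposition into a free wave and a part spreading no faster than $\sqrt t$.

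\subsection{Main result}
We solve problem \ref{prob} for a class of data containing $\Sigma=\{f\in H^1:xf\in L^2\}$. Convergence of measures is always tested against bounded continuous functions.

\begin{thm}[Main result]\label{thm:main}
Let $u_0\in H^s(\R^2)$ with $s>1/3$ and $xu_0\in L^2$. Then \eqref{eq:DS} has a unique semi-Strichartz solution $u$. There are finite, possibly empty, sets $\B\subset(0,\infty)\times\R^2$ and $\B_\infty\subset\R^2$, a number $m_b\ge M(Q)$ for each element $b$ of these sets, and $u_+\in L^2$, such that
\begin{equation}\label{eq:mass}
M(u_0)=M(u_+)+\sum_{b\in\B}m_b+\sum_{v\in\B_\infty}m_v
\end{equation}
and the following hold.
\begin{enumerate}[(i)]
\item Outside $\B$, $u$ belongs to $L^4_{loc}$ and solves \eqref{eq:DS} in the sense of distributions. It is a strong solution on $[t_1,t_2]$ whenever $\B$ does not meet $(t_1,t_2]\times\R^2$.
\item Let $\B_T=\{x:(T,x)\in\B\}$ be nonempty. As $t\uparrow T$, we have $|u(t)|^2\to|u(T)|^2+\sum_{x\in\B_T}m_{(T,x)}\delta_x$. For all $A\ge2$,
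\begin{equation}\label{eq:conf}
\limsup_{t\uparrow T}\int_{\dist(x,\B_T)\ge A\sqrt{T-t}}|u(t)-u(T)|^2dx\lesssim_u\frac{\log A}{A^2}.
\end{equation}
\item Let $q(t)=u(t)-e^{it\Delta}u_+$. As $t\to\infty$, we have $t^2|q(t,tx)|^2dx\to\sum_{v\in\B_\infty}m_v\delta_v$. For all $A\ge2$,
\[
\limsup_{t\to\infty}\int_{\dist(x,t\B_\infty)\ge A\sqrt t}|q(t)|^2dx\lesssim_u\frac{\log A}{A^2}.
\]
\end{enumerate}
\end{thm}

In particular, the singular points and the clusters together number at most $M(u_0)/M(Q)$. The theorem is a dispersive counterpart of Struwe's theorem on the harmonic map flow of surfaces \cite{Str}.

\begin{remark}
To our knowledge, the continuation through all singular times, the finiteness of $\B$, the parabolic localization, and (iii) are new for the cubic NLS as well, even for Schwartz data. We claim no novelty for the qualitative part of (ii) at the first singular time of an $H^1$ solution with $\gamma=0$, although we do not use \cite{MD}. For $\gamma=0$, the log-log solutions \cite{MR2} and their pseudoconformal images show that the power $1/2$ in (ii) and (iii) is optimal.
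\end{remark}

\begin{remark}
Theorem \ref{thm:main} falls short of full soliton resolution. We do not identify the clusters with solitons, nor do we show that the $m_b$ lie in a discrete set. We also do not treat general $L^2$ data.
\end{remark}

\subsection{Outline of the proof}
\subsubsection{A virial inequality at arbitrary mass}
Localized virial arguments, as in \cite{OT}, need a weight which is quadratic wherever the solution concentrates. We do not know in advance where that is. Recent nonradial blowup results for intercritical equations \cite{Ya,FB} face the same obstacle. We consider all half-planes at once. For a unit vector $\omega$, set
\[
\Phi_\omega(t,a)=\int(x\cdot\omega-a)_+|u(t,x)|^2dx,\qquad \D_\tau m(t)=m(t+\tau)+m(t-\tau)-2m(t).
\]

\begin{thm}[Almost convexity]\label{thm:virial}
Let $u\in C([t-\tau,t+\tau];\Sigma)$ solve \eqref{eq:DS} with mass at most $M$. Then, for every $\omega$,
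\[
\int_\R\big(\D_\tau\Phi_\omega(t,a)\big)_-\,da\le C(M)\,\tau .
\]
\end{thm}

A concentrated bubble produces a convex corner of $\Phi_\omega(t,\cdot)$, and no smooth function touches such a corner from above. Hence, as in the theory of viscosity solutions, a comparison argument needs the equation only on strips of small mass. On those strips Strichartz estimates apply.

\subsubsection{Infinite energy}
If $E(u)$ is finite, the variance identity turns theorem \ref{thm:virial} into a two-sided bound. This makes $|u(t)|^2$ weakly log-Lipschitz in time, which yields (ii). After a blowup the energy may be infinite, but its infinite part is carried by waves that have already focused and are moving away. We subtract these waves and bound a modified energy from above. The modified energy is of the type used for random data, for example in \cite{KMV}.

\subsubsection{Closing the induction}
The subtraction requires the outgoing waves to decay like $N^{-\sigma}$ in $L^4_{t,x}$ at frequency $N$, for some $\sigma>1/3$. The two-sided virial bound gives scale-invariant estimates outside a parabola at each singular point. These produce the required decay for $\sigma<1/2$, so the argument can be repeated.

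\subsection{Organization of the paper}
Section \ref{sec:pre} collects standard facts, and section \ref{sec:vir} proves theorem \ref{thm:virial}. Section \ref{sec:out} introduces the outgoing waves, and section \ref{sec:ap} proves a priori bounds in their presence. Section \ref{sec:sing} analyzes a singular time. Section \ref{sec:end} completes the proof of theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p_{t,x}$ norm over the time interval under discussion. We put $S=L^\infty_tL^2_x\cap L^4_{t,x}$ and $S'=L^1_tL^2_x+L^{4/3}_{t,x}$. For dyadic $N\ge2$, $P_N$ is the smooth Littlewood-Paley projector to $N/2\le|\xi|\le2N$, and $P_1=P_{\le1}$. Finally,
\[
\rho=|u|^2,\qquad d_yf=f(\cdot+y)-f,\qquad\Pi(\omega,a,r)=\{x:|x\cdot\omega-a|\le r\}.
\]

\subsection{Basic estimates}
We use the Strichartz estimate $\|v\|_S\lesssim\|v(t_0)\|_{L^2}+\|(i\p_t+\Delta)v\|_{S'}$. If its right side is finite on a bounded interval $[t_0,T)$, then $v(t)$ converges in $L^2$ as $t\to T$. The dispersive estimate and the Stein-Weiss inequality \cite{SW} give
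\begin{equation}\label{eq:SW}
\Big\|t^\beta\int_0^\infty\|e^{i(t-t')\Delta}f(t')\|_{L^4_x}dt'\Big\|_{L^4_t(0,\infty)}\lesssim\|t^\beta f\|_{4/3},\qquad0\le\beta<\tfrac14 .
\end{equation}

The operator $\E$ is bounded on $L^2(\jp x^{2\alpha}dx)$ for $|\alpha|<1$, since these are $A_2$ weights \cite{St}. In particular,
\begin{equation}\label{eq:lip}
\|V_uu-V_vv\|_{L_x^{4/3}}\lesssim\big(\|u\|_{L^4_x}^2+\|v\|_{L^4_x}^2\big)\|u-v\|_{L^4_x}.
\end{equation}
Away from the origin, the kernel of $\E$ is $O(|x|^{-2})$. If $\Omega'$ contains the $\ell$-neighborhood of $\Omega$, splitting $\rho$ at the boundary of $\Omega'$ therefore gives
\begin{equation}\label{eq:loc}
\|1_\Omega V_uu\|_{S'(I)}\lesssim\|u\|^3_{L^4(I\times\Omega')}+\ell^{-2}|I|\,M(u)\|u\|_{L^\infty_tL^2_x(I\times\Omega)}.
\end{equation}
Similarly, given $R>0$, set $g^\sharp=|g|+|\E(g1_{|y|\ge2^{n-1}R})|$ on $2^nR\le|x|<2^{n+1}R$, $n\ge0$. For $|x|\ge R$ and $\alpha>0$, summation over the annuli gives
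\begin{equation}\label{eq:ext}
|g+\gamma\E g|\le g^\sharp+C|x|^{-2}\|g\|_{L^1},\qquad\||x|^\alpha g^\sharp\|_{L^2(|x|\ge R)}\lesssim_\alpha\||x|^\alpha g\|_{L^2(|x|\ge R/2)}.
\end{equation}

Lastly, suppose that $e\ge0$ satisfies $\int_{t-\tau/2}^{t+\tau/2}e\le B_0+B_1\tau$ whenever $[t-\tau,t+\tau]\subset I$. A Whitney decomposition of $I$ and Cauchy-Schwarz yield
\begin{equation}\label{eq:whit}
\int_Ie^{1/2}dt\lesssim(B_0|I|)^{1/2}+B_1^{1/2}|I|.
\end{equation}

\subsection{Local theory and conservation laws}
We use the following facts from \cite{Ca,GS}. Each $L^2$ datum has a unique maximal strong solution, which conserves mass. The existence time is bounded below on compact subsets of $L^2$. On compact subintervals of the lifespan, the solution depends continuously in $S$ on the datum. If the datum is in $H^1$ or $\Sigma$, the solution is continuous in that space and conserves momentum and energy. In the latter case $\nabla u,xu\in S$ on compact subintervals, and we call $u$ a \emph{$\Sigma$-solution}.

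Let $\phi_j=\p_j\p_1\Delta^{-1}\rho$. Then $2\rho\p_jV_u=-\p_l\Theta_{jl}$, where
\[
\Theta_{jl}=-\delta_{jl}\rho^2+\gamma\big(2\phi_j\phi_l-\delta_{jl}(\phi_1^2+\phi_2^2)-2\delta_{l1}\rho\phi_j\big),\qquad\Theta_{11}+\Theta_{22}=-2\rho V_u.
\]
For a $\Sigma$-solution and $k\in C_c^2(\R)$, the local conservation of mass and momentum gives
\begin{equation}\label{eq:vir}
\frac{d^2}{dt^2}\int k(a)\Phi_\omega(t,a)da=\int\Big(k(x\cdot\omega)\big(4|\p_\omega u|^2+\Theta_{jl}\omega_j\omega_l\big)-k''(x\cdot\omega)\rho\Big)dx .
\end{equation}
For $\Omega\subset\Omega'$, the $L^2$ bound for $\rho\mapsto\phi_j$, the decay of its kernel, and Minkowski's inequality give
\begin{equation}\label{eq:theta}
\int_\Omega|\Theta|dx\lesssim\int_{\Omega'}|u|^4dx+\Big(\int_{\R^2\setminus\Omega'}\frac{\rho(y)}{\dist(y,\Omega)}dy\Big)^2.
\end{equation}
We pass from derivatives to differences by
\begin{equation}\label{eq:D}
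\D_\tau m(t)=\int_{t-\tau}^{t+\tau}(\tau-|t'-t|)m''(t')dt'=\int_0^\tau\int_{t-\varsigma}^{t+\varsigma}m''(t')\,dt'd\varsigma.
\end{equation}

\section{The virial inequality}\label{sec:vir}
In this section $u$ is a $\Sigma$-solution of mass at most $M$, and constants may depend on $M$. Let $k(a)=c(1-a^2)_+^4$ with $\int k=1$, and let $p(a)=(1+|a|)^{-2}$.

\subsection{Strips of small mass}
\begin{lemma}[Strip estimates]\label{lem:strip}
There is $\eta_0=\eta_0(M)>0$ with the following property. Let $I$ be a compact interval with $|I|\le2r^2$, and suppose that $\int_{\Pi(\omega,a_0,r)}\rho(t)\le\eta\le\eta_0$ on $I$. Set
\begin{gather*}
e(t)=\int k\Big(\frac{x\cdot\omega-a_0}r\Big)|\p_\omega u|^2dx,\qquad G(t)=\int k\Big(\frac{a-a_0}r\Big)\Phi_\omega(t,a)da,\\
\Lambda=\eta+\sup_{t\in I}\int p\Big(\frac{x\cdot\omega-a_0}r\Big)\rho\,dx.
\end{gather*}
Then
\begin{gather}
\|u\|^4_{L^4(I\times\Pi(\omega,a_0,r/2))}\lesssim\eta^2+\eta^{3/2}r^{-1}\int_Ie^{1/2},\label{eq:s1}\\
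\int_IG''\ge3\int_Ie-C\Lambda,\label{eq:s2}\\
\int_{t-\tau/2}^{t+\tau/2}e\lesssim1+\frac1\tau\int_{|a-a_0|\le r}|\D_\tau\Phi_\omega(t,a)|da\quad\text{if }[t-\tau,t+\tau]\subset I.\label{eq:s3}
\end{gather}
\end{lemma}
\begin{proof}
By symmetry we may take $r=1$ and $a_0=0$. For $n\ge1$, let $\Omega_n=\Pi(\omega,0,1-2^{-n})$. Choose cutoffs $\chi_n(x\cdot\omega)$, equal to $1$ on $\Omega_n$ and supported in $\Omega_{n+1}$, with $|\chi_n^{(j)}|\lesssim2^{nj}$. Put $g=1+\eta^{-1/2}e^{1/2}$. Since $k\gtrsim16^{-n}$ on $\Omega_{n+1}$,
\[
\|[\Delta,\chi_n]u(t)\|_{L^2}=\|2\chi_n'\p_\omega u+\chi_n''u\|_{L^2}\lesssim8^n\eta^{1/2}g(t).
\]
Let $A_n$ be the supremum of $\|u\|_{L^4(I'\times\Omega_n)}$ over intervals $I'\subset I$ with $\int_{I'}g\le8^{-n}$. Such an interval has length at most $8^{-n}$, and it is a union of $64$ intervals admissible for $A_{n+2}$. The Strichartz estimate for $\chi_nu$ and \eqref{eq:loc} give
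\[
A_n\le C\eta^{1/2}+CA_{n+2}^3 .
\]
Since $u\in L^4(I\times\R^2)$, we have $A_n\to0$. If $\eta_0$ is small, downward induction gives $A_n\le2C\eta^{1/2}$ for all $n$. Hence
\[
\|u\|^4_{L^4(I\times\Omega_n)}\lesssim\eta^2\Big(1+8^n\int_Ig\Big),
\]
and the case $n=1$ is \eqref{eq:s1}.

Next, $k(x\cdot\omega)\lesssim\sum_n16^{-n}1_{\Omega_n}$, and $\dist(y,\Omega_n)\gtrsim2^{-n}(1+|y\cdot\omega|)$ for $y\notin\Omega_{n+1}$. By \eqref{eq:theta} and Cauchy-Schwarz,
\[
\int_I\!\int k|\Theta|\le C\sum_n16^{-n}\Big(\eta^2+8^n\eta^2\int_Ig+4^nM\Lambda\Big)\le C\Lambda+C\eta^{3/2}\Big(\int_Ie\Big)^{1/2}\le C\Lambda+\int_Ie .
\]
The term with $k''$ in \eqref{eq:vir} is $O(\eta)$, so \eqref{eq:s2} follows. For \eqref{eq:s3}, apply \eqref{eq:s2} on $[t-\varsigma,t+\varsigma]$ and integrate in $\varsigma$, using \eqref{eq:D}.
\end{proof}

\subsection{Proof of theorem \ref{thm:virial}}
By scaling we may take $t=0$ and $\tau=1$, and we assume $u\ne0$. All convolutions below are in $a$. Write $\Phi=\Phi_\omega$ and $\nu=\Phi_{aa}\ge0$, so that $\nu(t)$ is the marginal of $\rho(t)$. For a large $L=L(M)$, let $\kappa=\frac1{2L}1_{[-L,L]}$ and $\pi_L(a)=\frac1\pi\frac L{L^2+a^2}$. Define
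\begin{gather*}
G=k*\Phi,\qquad\ell(t)=\tfrac{1-t}2\,\kappa*G(-1)+\tfrac{1+t}2\,\kappa*G(1),\qquad\beta=\pi_L*(\nu(-1)+\nu(1)),\\
\Psi(t,a)=G(t,a)-\ell(t,a)-L(1-t^2)\beta(a).
\end{gather*}
With absolute constants,
\begin{equation}\label{eq:beta}
0<\beta\le M/L,\qquad|\beta''|\lesssim L^{-2}\beta,\qquad\ell_{aa}\lesssim\beta,\qquad p*\beta\lesssim\beta.
\end{equation}
The third bound holds because $\kappa*k\lesssim\pi_L$. The fourth holds because $p\lesssim\pi_1$ and $\pi_1*\pi_L=\pi_{L+1}\le2\pi_L$.

We claim that $\Psi\le0$. At $t=\pm1$ this follows from the convexity of $G$ in $a$. As $a\to+\infty$, $\Phi$ tends to $0$. As $a\to-\infty$, it approaches $\int(x\cdot\omega-a)\rho\,dx$, which is affine in $t$. Both limits are uniform in $t$, so $\limsup_{|a|\to\infty}\sup_t\Psi\le0$. If the claim fails, $\Psi$ therefore attains its maximum at a point $(t_*,a_*)$ with $|t_*|<1$.

Put $\psi(t)=\Psi(t,a_*)$ and $\beta_*=\beta(a_*)$. Let $I$ be the component of $t_*$ in $\{t\in[-1,1]:\psi(t)\ge\psi(t_*)-\beta_*\}$. Since $p''=6(1+|a|)^{-4}-4\delta_0$ and $\Psi$ is Lipschitz in $a$, for $t\in I$ we have
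\[
(p*\Psi_{aa})(t,a_*)=6\int\frac{\Psi(t,a_*+b)-\Psi(t,a_*)}{(1+|b|)^4}db\le4\beta_* .
\]
Together with \eqref{eq:beta} and $p\le4p*k$, this gives $(p*\nu)(t,a_*)\lesssim\beta_*\le M/L$ on $I$. For large $L$, lemma \ref{lem:strip} thus applies on every subinterval of $I$, with $r=1$, $a_0=a_*$, and $\Lambda\lesssim\beta_*$. Since $\psi'(t_*)=0$ and $\psi''=G_{tt}(\cdot,a_*)+2L\beta_*$, \eqref{eq:s2} yields
\[
\psi(t)-\psi(t_*)\ge\beta_*\big(L|t-t_*|^2-C_1|t-t_*|\big),\qquad t\in I,
\]
where $C_1\ge1$ is independent of $L$. Take $L>C_1^2$. The right side is then at least $-\beta_*/4$, which forces $I=[-1,1]$. At an endpoint with $|t-t_*|\ge1$ we obtain $\psi(t)>\psi(t_*)$. This contradiction proves the claim.

By convexity, $\Phi(0)\le G(0)$. Hence $\Psi(0,\cdot)\le0$ implies
\[
-\D_1\Phi(0)\le\sum_\pm\big(\kappa*k*\Phi(\pm1)-\Phi(\pm1)\big)+2L\beta .
\]
All terms on the right are nonnegative. Each term of the sum has integral $\frac12M(u)\int b^2(\kappa*k)(b)db\lesssim ML^2$, and $\int\beta\le2M$. This completes the proof. \qed

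\section{Outgoing waves}\label{sec:out}
From now on we fix $\sigma$ with $1/3<\sigma<\min\{s,1/2\}$.

\subsection{Definitions}
\begin{mydef}[Outgoing wave]
Let $\F$ be the vector space of functions $h$ such that $\jp xh\in L^2$ and, for every $L>0$,
\[
\|t^{\sigma/2}e^{it\Delta}d_yh\|_{L^4((0,L)\times\R^2)}\le C_L|y|^\sigma\qquad\forall y\in\R^2.
\]
A free solution $Z$ is \emph{outgoing at time $t_0$} if it is a finite sum of waves $Z_k=e^{i(t-T_k)\Delta}h_k$ with $h_k\in\F$ and $T_k<t_0$.
\end{mydef}

By the Strichartz estimate, $\F$ contains every $h\in H^\sigma$ with $xh\in L^2$.

Let $Z$ be outgoing at $t_0$, and fix a bounded interval $[t_0,T]$. In this section, constants may depend on this interval and on the $h_k,T_k$. \emph{All bounds, including those written $o(\cdot)$, hold uniformly in $n$ when $Z$ is replaced by $P_{\le n}Z\in C_t\Sigma$.}

Put $\Gamma_k=x+2i(t-T_k)\nabla$, so that $\Gamma_kZ_k=e^{i(t-T_k)\Delta}(xh_k)$. The sequence
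\[
b_N=N^{-1}+\sum_k\big(\|P_Nh_k\|_{L^2}+\|P_N(xh_k)\|_{L^2}\big)
\]
is square summable, and $\|\Gamma_kP_NZ_k\|_S\lesssim b_N$. Since $t-T_k\sim1$, we have $\|d_yZ_k\|_4\lesssim|y|^\sigma$. It follows that $\|P_NZ_k\|_4\lesssim N^{-\sigma}$, and then that $\|xP_NZ_k\|_4\lesssim N^{1-\sigma}$. H\"older's inequality and the bound $|\nabla Z_k|\lesssim|\Gamma_kZ_k|+|xZ_k|$ now give
\begin{equation}\label{eq:Z}
\|\jp x^{1/3}P_NZ\|_4\lesssim N^{1/3-\sigma},\qquad\|\jp x^{1/3}Z\|_4+\|\jp x^{-2/3}\nabla Z\|_4\lesssim1 .
\end{equation}
Here we used $\sigma>1/3$ to sum in $N$.

\subsection{Restarting the flow}
\begin{lemma}[Restart]\label{lem:restart}
Let $Z$ be outgoing at $T$, let $h\in\F$, and let $u$ be the strong solution with $u(T)=h+Z(T)$. For $t_0>T$ close to $T$, $u(t_0)$ is the value at $t_0$ of a wave which is outgoing at $t_0$.
\end{lemma}
\begin{proof}
Take $T=0$. We work on $[0,t_0]$, where $t_0\le1$ is chosen so that $\|u\|_4$ is small. Let $w=u-Z$. It suffices to show that
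\[
h'=e^{-it_0\Delta}w(t_0)=h+i\int_0^{t_0}e^{-it\Delta}V_uu\,dt
\]
belongs to $\F$. By \eqref{eq:SW} and \eqref{eq:lip},
\[
\|t^{\sigma/2}d_yw\|_4\lesssim|y|^\sigma+\|t^{\sigma/2}d_y(V_uu)\|_{4/3}\lesssim|y|^\sigma+\|u\|_4^2\|t^{\sigma/2}d_yw\|_4.
\]
Thus both norms are $O(|y|^\sigma)$. Another application of \eqref{eq:SW} shows that $h'$ satisfies the spacetime bound in the definition of $\F$.

It remains to bound $\|xh'\|_{L^2}=\|\Gamma w(t_0)\|_{L^2}$, where $\Gamma=x+2it\nabla$. After truncating the data by $P_{\le n}$, we may assume that $B=\|\Gamma w\|_S$ is finite, provided that our bound is uniform. For $f=P_Nw(t)$ or $f=P_{\le N}w(t)$, we have $\|xf\|_{L^4}\lesssim\|\Gamma w\|_{L_x^4}+\|w\|_{L_x^4}+tN\|f\|_{L^4}$. Hence
\[
\||x|^{1/3}f\|_{L^4}\lesssim\|f\|_{L^4}^{2/3}\big(\|\Gamma w\|_{L_x^4}+\|w\|_{L_x^4}\big)^{1/3}+(tN)^{1/3}\|f\|_{L^4}.
\]
Apply this to $P_{\le N}w(t)$ with $N\sim1/t$, and to each higher dyadic piece. We know that $\|t^{\sigma/2}P_Nw\|_4\lesssim N^{-\sigma}$. Therefore $\|1_{t\gtrsim1/N}P_Nw\|_4\lesssim N^{-\sigma/2}$ and $\|(tN)^{1/3}P_Nw\|_4\lesssim N^{1/3-\sigma}$. Summing in $N$ and using \eqref{eq:Z}, we obtain
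\[
\|\jp x^{1/3}u\|_4\lesssim1+B^{1/3}.
\]
Now $\Gamma(V_uu)=V_u\Gamma u+u\,(1+\gamma\E)(\bar u\Gamma u-u\overline{\Gamma u})$. We substitute $\Gamma u=\Gamma w+\Gamma Z$. For the terms containing $\Gamma Z$, we use the weighted bound for $\E$ with $\alpha=2/3$ and $\alpha=-1/3$. This gives
\[
B\lesssim1+\|u\|_4^2B+\|\jp x^{1/3}u\|_4^2\|\jp x^{-2/3}\Gamma Z\|_4\lesssim1+\|u\|_4^2B+B^{2/3}.
\]
Hence $B\lesssim1$.
\end{proof}

\subsection{The far field}
Modulo $\Sigma$, an outgoing wave can be supported as far away as we wish.

\begin{lemma}[Far field]\label{lem:far}
For every large $R$ there is $z\in C([t_0,T];L^2)$, vanishing for $|x|\le10R$, with the following properties. Uniformly in $R$, the function $f_0=(i\p_t+\Delta)z$ satisfies $\|f_0\|_{L^\infty_t\Sigma}\lesssim1$, and
\begin{equation}\label{eq:z1}
\begin{gathered}
\|z\|_{L^\infty_tL^4_x}+\||x|^{1/3}z\|_4+\||x|^{-5/3}\p_tz\|_4+\||x|^{-2}\p_tz\|_{L^\infty_tL^2_x}\lesssim1,\\
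\|d_yz\|_4\lesssim|y|^\sigma .
\end{gathered}
\end{equation}
As $R\to\infty$,
\begin{equation}\label{eq:z2}
\|z\|_S=o(1),\qquad\|Z-z\|_{L^\infty_t\Sigma}+\sup_{t,\omega}\|\p_\omega z(t)\|_{L^2(\Pi(\omega,0,4R))}=o(R).
\end{equation}
The functions $z$ associated with $P_{\le n}Z$ lie in $C^1_tH^2_x\cap C_t\Sigma$ and converge in $S$ to the one associated with $Z$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and let $\chi_N=\chi(x/cN)$ with $c>0$ small. The function $g=\chi_{4N}P_NZ_k$ has frequencies in $[N/4,4N]$, up to an error $O(N^{-10})$ in $H^2$. Hence
\[
N\|g\|_{L^2}\lesssim\|\nabla g\|_{L^2}+N^{-1}\lesssim\|\Gamma_kg\|_{L^2}+\|xg\|_{L^2}+N^{-1}\lesssim b_N+O_c(N^{-1})+cN\|g\|_{L^2}.
\]
The constant in front of the last term does not depend on $c$. Fixing $c$ small, we conclude that
\begin{equation}\label{eq:ell}
\|\nabla^jP_NZ(t)\|_{L^2(|x|\le4cN)}\lesssim N^{j-1}b_N,\qquad j=0,1,2.
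\end{equation}
Let $N_0$ be the least dyadic number with $cN_0\ge10R$, and define
\[
z=\sum_{N\ge N_0}(1-\chi_N)P_NZ=P_{\ge N_0}Z-\zeta,\qquad\zeta=\sum_{N\ge N_0}\chi_NP_NZ.
\]
By \eqref{eq:ell} and almost orthogonality in frequency, $\|\zeta\|_\Sigma^2\lesssim\sum_{N\ge N_0}b_N^2$. The summands of $f_0=-\sum[\Delta,\chi_N]P_NZ$ have boundedly overlapping supports, and their $\Sigma$ norms are $O(b_N)$. This bounds $f_0$.

For \eqref{eq:z2}, we use $\|P_{<N_0}h_k\|_\Sigma=o(N_0)$, together with the inequality $|\p_\omega f|\lesssim|\Gamma_kf|+|x\cdot\omega||f|$ for $f=P_{\ge N_0}Z_k$.

The $L^\infty_tL^4_x$ bound in \eqref{eq:z1} follows from $\|f\|_{L^4}^2\lesssim\|f\|_{L^2}\|\Gamma_kf\|_{L^2}$. The three spacetime $L^4$ bounds follow from \eqref{eq:Z} and $\|P_NZ\|_4\lesssim N^{-\sigma}$, since $|x|\gtrsim N$ on the support of the $N$th summand. Finally, $\sum_NN^2|x|^{-2}|1-\chi_N|\lesssim1$. By Cauchy-Schwarz,
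\[
\||x|^{-2}\p_tz\|_{L^2}^2\lesssim\sum_N\|N^{-2}\Delta P_NZ\|_{L^2}^2\lesssim1.\qedhere
\]
\end{proof}

\section{A priori bounds}\label{sec:ap}
In this section and the next, $u$ is a strong solution on a bounded interval $[t_0,T)$, and $u(t_0)=Z(t_0)$ with $Z$ outgoing at $t_0$. We take $z$ from lemma \ref{lem:far}, and we set $w=u-z$ and $\eta_0=\eta_0(M(u))$. Thus
\begin{equation}\label{eq:w}
(i\p_t+\Delta)w=-V_uu-f_0 .
\end{equation}

\begin{prop}[A priori bounds]\label{prop:ap}
For every sufficiently large $R$ the following hold, with constants depending on $u$ and $R$.
\begin{enumerate}[(a)]
\item Let $\varphi\in C^2(\R)$ be bounded, with $\supp\varphi''\subset[-3R,3R]$. Then $m_\varphi(t)=\int\varphi(x\cdot\omega)\rho\,dx$ satisfies $|\D_\tau m_\varphi(t)|\lesssim\tau\|\varphi''\|_{L^\infty}$ whenever $[t-\tau,t+\tau]\subset[t_0,T)$.
\item Let $|a_0|+r\le3R$ and $\tau_0\le\min\{r^2,T-t_0\}$. Suppose that $\int_{\Pi(\omega,a_0,r)}\rho\le\eta_0/2$ on $[T-\tau_0,T)$. Then, for $\tau\le\tau_0/4$,
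\[
\|u\|_{L^4([T-\tau_0,T)\times\Pi(\omega,a_0,r/2))}+\int_{T-2\tau}^{T-\tau}\int_{\Pi(\omega,a_0,r/2)}|\p_\omega u|^2\lesssim1.
\]
\item For $\tau\le(T-t_0)/4$,
\[
\|xw\|_{L^\infty_tL^2_x}+\|1_{|x|\ge2R}u\|_4+\int_{T-2\tau}^{T-\tau}\int_{|x|\ge R/2}|\nabla w|^2\lesssim1 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Replace $Z$ by $P_{\le n}Z$. The resulting $\Sigma$-solutions converge to $u$ in $S$ on compact subintervals of $[t_0,T)$. It suffices to bound them on $[t_0,t_1]$, for $t_1<T$ and $n$ large depending on $t_1$, with $R$ and all constants independent of $t_1$ and $n$. We suppress $n$.

We fix a small $\epsilon>0$ and then take $R$ large. In Steps 1--5, implicit constants do not depend on $\epsilon$ or $R$. Let
\[
\tilde E(t)=\tfrac12\|\nabla w(t)\|_{L^2}^2-U(u(t)),
\]
so that $\tilde E(t_0)\le o(R^2)$ by \eqref{eq:z2}. We make the bootstrap assumptions
\begin{equation}\label{eq:boot}
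\tilde E\le\epsilon^2R^2,\qquad\|1_{|x|\ge2R}u\|_4\le\epsilon^{1/2}
\end{equation}
on an initial segment of $[t_0,t_1]$, and we work on this segment.

\medskip\noindent\textbf{Step 1: Two-sided virial bound.}
Let $0\le b\le1$ be a standard cutoff at scale $R$, equal to $1$ on $[-3R,3R]$ and supported in $[-4R,4R]$. Let $\omega_1,\omega_2$ be orthonormal. We sum \eqref{eq:vir} over these directions and use $8\tilde E=\int(4|\nabla w|^2+\Theta_{11}+\Theta_{22})$. Estimating the terms with $z$ by \eqref{eq:z2}, we find
\begin{multline*}
\sum_j\frac{d^2}{dt^2}\int b\,\Phi_{\omega_j}da+4\sum_j\int(1-b(x\cdot\omega_j))|\p_{\omega_j}w|^2dx\\
\le8\tilde E+C\int_{|x|\ge3R}|\Theta|+C\epsilon^2R^2+C\epsilon R\|\nabla w\|_{L^2(|x|\ge10R)}.
\end{multline*}
By \eqref{eq:theta} and \eqref{eq:boot}, the time integral of the $\Theta$ term is $O(1)$. By theorem \ref{thm:virial},
\[
\int b\,\D_\tau\Phi_\omega\,da\ge\int_{|a|\le3R}|\D_\tau\Phi_\omega|da-C\tau.
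\]
We integrate against $d\lambda=(\tau-|t'-t|)_+dt'$. With $K=\int\|\nabla w\|^2_{L^2(|x|\ge10R)}d\lambda$, this gives
\[
\sum_j\Big(\int_{|a|\le3R}|\D_\tau\Phi_{\omega_j}|da+\iint_{|x\cdot\omega_j|\ge4R}|\p_{\omega_j}w|^2dx\,d\lambda\Big)\lesssim\tau+\epsilon^2R^2\tau^2+\epsilon R\tau\sqrt K.
\]
After averaging over rotations of the basis, the left side is $\gtrsim K$. This bounds $K$. Returning to a fixed basis, we obtain for every $\omega$ that
\begin{equation}\label{eq:two}
\int_{|a|\le3R}|\D_\tau\Phi_\omega(t,a)|da+K\lesssim\tau+\epsilon^2R^2\tau^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: Exterior mass.}
For $\varphi$ as in (a), we have $\D_\tau m_\varphi=\int\varphi''\,\D_\tau\Phi_\omega\,da$. Take a standard cutoff $\varphi$ which equals $0$ for $|a|\le R/40$ and $1$ for $|a|\ge R/20$. Then $|\D_\tau m_\varphi|\lesssim\epsilon^2$ by \eqref{eq:two}. On the compact interval $[t_0,(t_0+T)/2]$, we have $m_\varphi=o(1)$ as $R\to\infty$, uniformly in $\omega$ and in large $n$. Taking the second difference based at $t_0$, $(t_0+t)/2$, and $t$, we conclude that
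\begin{equation}\label{eq:extmass}
\int_{|x\cdot\omega|\ge R/20}\rho(t)\,dx\lesssim\epsilon^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: The annulus $R/2\le|x|\le10R$.}
Here $u=w$. Every point of this annulus has $R/10\le|x\cdot\omega|\le2R$ for two independent directions $\omega$. By compactness and scaling, there is a family of $O(1)$ strips $\Pi(\omega,a_0,R/20)$, with $R/10\le|a_0|\le2R$, whose middle halves cover each point in two uniformly independent directions. By \eqref{eq:extmass}, lemma \ref{lem:strip} applies to them with $\eta\sim\epsilon^2$.

From \eqref{eq:s3} and \eqref{eq:two}, each of these strips has $\int_{t-\tau/2}^{t+\tau/2}e\lesssim1+\epsilon^2R^2\tau$. Adding the bound for $K$ gives
\begin{equation}\label{eq:kin}
\int_{t-\tau/2}^{t+\tau/2}\int_{|x|\ge R/2}|\nabla w|^2\lesssim1+\epsilon^2R^2\tau .
\end{equation}
Then \eqref{eq:whit} and \eqref{eq:s1} yield
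\begin{equation}\label{eq:ann}
\|1_{|x|\ge R/2}\nabla w\|_{L^1_tL^2_x}\lesssim\epsilon R,\qquad\|1_{R/2\le|x|\le10R}u\|_4\lesssim\epsilon .
\end{equation}

\medskip\noindent\textbf{Step 4: Exterior Strichartz bounds.}
Let $\chi$ be a standard cutoff which equals $0$ for $|x|\le R$ and $1$ for $|x|\ge2R$. By \eqref{eq:w}, \eqref{eq:loc}, \eqref{eq:boot}, and \eqref{eq:ann},
\[
\|\chi w\|_S\lesssim o(1)+\epsilon+\epsilon^{3/2}\lesssim\epsilon.
\]
Since $\|z\|_4=o(1)$, this improves the second assumption in \eqref{eq:boot}.

Let $Y=\|x\chi w\|_S$, which is finite. By H\"older's inequality, \eqref{eq:ann}, and \eqref{eq:z1},
\[
W:=\||x|^{1/3}1_{|x|\ge R/2}u\|_4\lesssim\epsilon R^{1/3}+\epsilon^{2/3}Y^{1/3}+1 .
\]
The Strichartz estimate for $x\chi w$, with \eqref{eq:ext}, \eqref{eq:z2}, and \eqref{eq:ann}, gives $Y\lesssim\epsilon R+W^3\lesssim\epsilon R+\epsilon^2Y$. Therefore $Y\lesssim R$ and $W\lesssim R^{1/3}$.

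\medskip\noindent\textbf{Step 5: The modified energy.}
We have $\tilde E=E(u)-\re\jp{\nabla u,\nabla z}+\frac12\|\nabla z\|_{L^2}^2$, and $E(u)$ is conserved. Differentiating, we obtain
\[
\frac d{dt}\big(\tilde E+U(z)\big)=\re\jp{i\Delta w+iV_uu,f_0}-\re\jp{V_uu-V_zz,\p_tz}.
\]
Both $f_0$ and $\p_tz$ are supported in $|x|\ge10R$. The first term has time integral $O(R)$ by \eqref{eq:ann} and \eqref{eq:loc}. For the second, let $g=|u|^2-|z|^2$, so that $|g|\le|w|(|u|+|z|)$. By \eqref{eq:ext} with radius $10R$,
\[
|V_uu-V_zz|\le\rho^\sharp|w|+g^\sharp|z|+C|x|^{-2}(|w|+|z|),
\]
and
\[
\big\|1_{|x|\ge10R}|x|^{5/3}(\rho^\sharp|w|+g^\sharp|z|)\big\|_{4/3}\lesssim W^2Y+Y(W+1)\lesssim R^{5/3}.
\]
In view of \eqref{eq:z1}, we conclude that $\tilde E(t)\le\tilde E(t_0)+CR^{5/3}\le o(R^2)$. This improves the first assumption in \eqref{eq:boot}. By continuity, all the preceding bounds hold on $[t_0,t_1]$.

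\medskip\noindent\textbf{Step 6: Conclusion.}
We now allow constants to depend on $R$, so that the right side of \eqref{eq:two} is $O(\tau)$. This gives (a). Assertion (c) follows from Step 4 and \eqref{eq:kin}. Under the hypothesis of (b), the approximate solutions have mass at most $\eta_0$ in the strip on $[T-\tau_0,t_1]$. Then \eqref{eq:s3} gives the gradient bound. By \eqref{eq:whit} we have $\int e^{1/2}\lesssim\sqrt{\tau_0}\le r$, so \eqref{eq:s1} gives the $L^4$ bound. We let $n\to\infty$, using weak lower semicontinuity, and then let $t_1\to T$.
\end{proof}

\section{Analysis of a singular time}\label{sec:sing}
\subsection{Finitely many points}
\begin{prop}[Structure at time $T$]\label{prop:str}
There are $u^*\in L^2$, a finite set $X=\{x_j\}$, and numbers $m_j\ge M(Q)$ such that, as $t\uparrow T$,
\[
u(t)\rightharpoonup u^*,\qquad\rho(t)\to\mu=|u^*|^2+\sum m_j\delta_{x_j}.
\]
Moreover, $u\in L^4([t_0,T)\times K)$ for every compact $K\subset\R^2\setminus X$, and \eqref{eq:conf} holds with $\B_T=X$ and $u(T)=u^*$.
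\end{prop}
\begin{proof}
\textbf{Step 1: Convergence of the density.}
Let $(t_0+T)/2\le t<t'<T$ and $h=t'-t$. Let $n_0$ be maximal with $2^{n_0}h\le t'-t_0$. For any function $m$,
\[
m(t')-m(t)=2^{-n_0}\big(m(t')-m(t'-2^{n_0}h)\big)+\sum_{0\le n<n_0}2^{-n-1}\D_{2^nh}m(t'-2^nh).
\]
For $\varphi\in C_c^2$, proposition \ref{prop:ap}(a) gives $|m_\varphi(t')-m_\varphi(t)|\lesssim_\varphi\vartheta(h)$, where $\vartheta(h)=h\log(2+1/h)$. The measures $\rho(t)dx$ are tight by (c), since $z\in C([t_0,T];L^2)$. A finite measure is determined by its one-dimensional marginals. Hence $\rho(t)$ converges to a measure $\mu$.

Now fix $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. For $r\le1$ and $a$ in a bounded set, the second differences associated with $\varphi((\cdot-a)/r)$ are $O(\min\{\tau/r^2,1\})$. The same identity gives
\begin{equation}\label{eq:mod}
\Big|\int\varphi\Big(\frac{x\cdot\omega-a}r\Big)\big(\rho(t)dx-d\mu\big)\Big|\lesssim\vartheta\Big(\frac{T-t}{r^2}\Big).
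\end{equation}

\medskip\noindent\textbf{Step 2: Strong convergence off the atoms.}
Let $X=\{x:\mu(\{x\})\ge\eta_0/2\}$, a finite set. Consider a line $\{x\cdot\omega=a\}$ of $\mu$-measure less than $\eta_0/2$. Proposition \ref{prop:ap}(b) applies to a thin strip around it. On the middle half of this strip, $u\in L^4_{t,x}$ and $\p_\omega u\in L^1_tL^2_x$ near time $T$. The latter follows by Cauchy-Schwarz and summation over dyadic $\tau$. By \eqref{eq:loc} and the Strichartz estimate for $\chi(x\cdot\omega)u$, the solution converges in $L^2$ on a smaller strip.

Every $x\notin X$ lies on such a line, because all but countably many lines through $x$ have measure $\mu(\{x\})$. Using tightness, $u(t)$ converges to some $u^*$ in $L^2$ outside each neighborhood of $X$. This proves all assertions except $m_j\ge M(Q)$ and \eqref{eq:conf}.

\medskip\noindent\textbf{Step 3: The size of the atoms.}
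Suppose that $m_j<M(Q)$. Choose $\omega$ and $r$ so that, with $a(x)=(x-x_j)\cdot\omega$, the strip $\{|a|\le3r\}$ has $\mu$-measure less than some $M_1<M(Q)$ and contains no other point of $X$. By Step 2 and compactness, $u\in L^4_{t,x}$ and $\p_\omega u\in L^1_tL^2_x$ on $\{r/2\le|a|\le3r\}$ near time $T$.

Let $0\le\chi(a)\le1$ equal $1$ for $|a|\le r$ and vanish for $|a|\ge2r$. Then $v=\chi u$ satisfies
\[
(i\p_t+\Delta)v+V_vv=f:=[\Delta,\chi]u-v\,(1+\gamma\E)(\rho_1+\rho_2),
\]
where $\rho_1=(1-\chi^2)1_{|a|\le3r}\rho\in L^2_{t,x}$ and $\rho_2=1_{|a|>3r}\rho$. The potential generated by $\rho_2$ is bounded on $\supp\chi$. The potential generated by $\rho_1$ is bounded on $\{|a|\le r/2\}$, and $v\in L^4_{t,x}$ outside this set. Hence $\|f\|_{S'([t_1,T))}\to0$ as $t_1\to T$.

For $t_1$ near $T$, we have $M(v(t_1))\le M_1$. By theorem \ref{thm:below}, the solution $\tilde v$ with $\tilde v(t_1)=v(t_1)$ satisfies $\|\tilde v\|_4\le C(M_1)$. Divide $[t_1,T)$ into $O_{M_1}(1)$ intervals on which $\|\tilde v\|_4$ is small. On each interval in turn, we apply the Strichartz estimate, \eqref{eq:lip}, and a continuity argument to $v-\tilde v$. For $t_1$ close enough to $T$, this shows that $v\in L^4([t_1,T)\times\R^2)$. Then $v(t)$ converges in $L^2$, which contradicts $m_j>0$.

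\medskip\noindent\textbf{Step 4: Parabolic localization.}
Note that $|u(t)-u^*|^2\to\sum m_j\delta_{x_j}$. Let $\omega$ be a direction for which the numbers $x_j\cdot\omega$ are distinct, and let $r=cA\sqrt{T-t}$. By \eqref{eq:mod}, the strip $\Pi(\omega,x_j\cdot\omega,2r)$ carries $\rho(t)$-mass at least $m_j-CA^{-2}\log A$. Its $|u^*|^2$-mass tends to zero. Hence $|u(t)-u^*|^2$ has mass $O(A^{-2}\log A)+o(1)$ outside the union of these strips.

We intersect the unions for two independent directions. The result is a union of parallelograms of diameter $O(r)$ with fixed centers. Those whose centers are not in $X$ carry mass $o(1)$. For $c$ small, this proves \eqref{eq:conf}.
\end{proof}

\subsection{The remainder is outgoing}
\begin{prop}[Reproduction]\label{prop:rep}
We have $u^*-Z(T)\in\F$.
\end{prop}
\begin{proof}
Fix a large $R$ with $X\subset B(0,R)$, and put $w^*=u^*-z(T)$. Since $(Z-z)(T)\in\Sigma\subset\F$, it suffices to show that $w^*\in\F$. Proposition \ref{prop:ap}(c) gives $xw^*\in L^2$.

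For a small dyadic $r_0$, take a smooth partition of unity $1=\theta_\infty+\sum_j\sum_{r\le r_0}\theta_{j,r}$ on $\R^2\setminus X$. Here $r$ is dyadic, $\theta_{j,r}$ is a rescaled bump supported in $r/2\le|x-x_j|\le2r$, and $\theta_\infty$ is supported in $\dist(x,X)\ge r_0$. Let $\theta$ be any one of these functions, with $r=r_0$ in the case of $\theta_\infty$. Let $\Omega$ be the $r/4$-neighborhood of $\supp\theta$.

\medskip\noindent\textbf{Step 1: Scale-invariant bounds.}
We claim that there is $c>0$ such that, uniformly in $\theta$ and $\tau\le cr^2$,
\begin{equation}\label{eq:si}
\|u\|_{L^4([T-2cr^2,T)\times\Omega)}+\int_{T-2\tau}^{T-\tau}\int_\Omega|\nabla w|^2\lesssim1 .
\end{equation}
Fix three pairwise independent directions, each separating the points of $X$. Let $\theta=\theta_{j,r}$ and $x\in\Omega$. For two of these directions, $|(x-x_j)\cdot\omega|\ge4c_1r$, with a fixed $c_1>0$. If $r_0$ is small, the strip $\Pi(\omega,x\cdot\omega,2c_1r)$ misses $X$. It then has $\mu$-measure at most $\eta_0/4$, by the absolute continuity of $|u^*|^2dx$.

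By \eqref{eq:mod}, the strip $\Pi(\omega,x\cdot\omega,c_1r)$ has $\rho(t)$-mass at most $\eta_0/2$ for $T-t\le8cr^2$, provided that $c$ is small. We now obtain \eqref{eq:si} from proposition \ref{prop:ap}(b), applied to $O(1)$ strips.

For $\theta_\infty$, each point of $\overline\Omega\cap\{|x|\le2R\}$ lies on two lines of $\mu$-measure zero, so we may use (b) and compactness. On $|x|\ge2R$ we use (c).

\medskip\noindent\textbf{Step 2: Regularity away from $X$.}
Let $0<|y|\le cr$ and $\tau=r|y|$, where we may assume $c\le1/8$. By \eqref{eq:si}, there is $t_\tau\in[T-2\tau,T-\tau]$ with $\|\nabla w(t_\tau)\|_{L^2(\Omega)}\lesssim\tau^{-1/2}$. On $[t_\tau,T)$, the function $v=\theta d_yw$ satisfies
\[
\|v(t_\tau)\|_{L^2}\lesssim(|y|/r)^{1/2},\qquad(i\p_t+\Delta)v=[\Delta,\theta]d_yw-\theta d_yf_0-\theta d_y(V_uu).
\]
By \eqref{eq:si}, the first two forcing terms have $L^1_tL^2_x$ norm
\[
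\lesssim\sqrt\tau/r+\tau/r^2+|y|\lesssim(|y|/r)^{1/2}.
\]

For the last term, let $\rho_1=1_\Omega\rho$. The potential generated by $\rho-\rho_1$ is $O(r^{-2})$ within distance $r/8$ of $\supp\theta$, so it contributes $O(\tau/r^2)$. For the rest, we use
\[
\theta d_y\E\rho_1=\E(\theta d_y\rho)+[\theta,\E]d_y\rho_1.
\]
The symbol $\mathfrak e$ of $\E$ satisfies $|\mathfrak e(\xi)-\mathfrak e(\xi')||\xi'|\lesssim|\xi-\xi'|$. By Plancherel's theorem and Young's inequality,
\[
\|[\theta,\E]d_y\rho_1\|_2\lesssim|y|\,\|\widehat{\nabla\theta}\|_{L^1}\|\rho_1\|_2\lesssim|y|/r.
\]
Every remaining term contains the factor $\theta d_yu=v+\theta d_yz$. Thus, by \eqref{eq:z1}, for each interval $I\subset[t_\tau,T)$,
\[
\|\theta d_y(V_uu)\|_{S'(I)}\lesssim\|u\|^2_{L^4(I\times\Omega)}\|v\|_{L^4(I\times\R^2)}+|y|/r+|y|^\sigma .
\]
By \eqref{eq:si}, we can divide $[t_\tau,T)$ into $O(1)$ intervals on which the first term is absorbed. Letting $t\to T$, we obtain
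\begin{equation}\label{eq:reg}
\|d_y(\theta w^*)\|_{L^2}\lesssim\min\{1,|y|/r\}^{1/2}+|y|^\sigma .
\end{equation}
This bound is trivial for $|y|>cr$, so it holds for all $y$.

\medskip\noindent\textbf{Step 3: Summation.}
By \eqref{eq:reg} and the Strichartz estimate, $\theta_\infty w^*\in\F$. If $g$ is supported in a ball of radius $3r$, then
\[
\|t^{\sigma/2}e^{it\Delta}g\|_{L^4((0,\infty)\times\R^2)}\lesssim r^\sigma\|g\|_{L^2}.
\]
Indeed, for $t\le r^2$ we use the Strichartz estimate. For $t\ge r^2$ we use $\|e^{it\Delta}g\|_{L^4}\lesssim t^{-1/2}r^{1/2}\|g\|_{L^2}$ and $\sigma<1/2$. We apply this to $d_y(\theta_{j,r}w^*)$ if $|y|\le r$, and to its two terms separately otherwise. Since $0<\sigma<1/2$,
\[
\sum_{j,r}\|t^{\sigma/2}e^{it\Delta}d_y(\theta_{j,r}w^*)\|_4\lesssim\sum_{r\le r_0}r^\sigma\big(\min\{1,|y|/r\}^{1/2}+|y|^\sigma\big)\lesssim|y|^\sigma .
\]
Hence $w^*\in\F$.
\end{proof}

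\section{Proof of the main theorem}\label{sec:end}
\subsection{Existence, uniqueness, and the singular set}
If two semi-Strichartz solutions agree on $[0,t)$, then they agree at $t$ by weak continuity. They agree slightly beyond $t$ by the uniqueness of strong solutions. This proves uniqueness.

For existence, suppose that $u$ has been constructed up to a time $T'$, and that
\begin{equation}\label{eq:ind}
u(T')=h+Z(T')\quad\text{with }h\in\F\text{ and }Z\text{ outgoing at }T'.
\end{equation}
This holds at $T'=0$ with $Z=0$. Continue $u$ as a maximal strong solution on $[T',T)$, and stop if $T=\infty$. Otherwise, lemma \ref{lem:restart} places us in the setting of sections \ref{sec:ap} and \ref{sec:sing}, and we define $u(T)=u^*$. By proposition \ref{prop:rep}, \eqref{eq:ind} holds at time $T$.

The set $X$ of proposition \ref{prop:str} is nonempty. Otherwise $u(t)$ would converge strongly, and the solution would extend past $T$. Thus the mass drops by $\sum m_j\ge M(Q)$ at time $T$, and the construction ends after finitely many steps.

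Let $\B$ be the union of the sets $\{T\}\times X$. Proposition \ref{prop:str} gives (ii) and the $L^4_{loc}$ bound in (i). By \eqref{eq:loc}, $V_uu$ is locally integrable outside $\B$. Weak continuity then shows that the equation holds there across each singular time.

\subsection{Large time behavior}
The datum $\tilde u_0=e^{-i|x|^2/4}u_0$ has finite variance. It lies in $H^\sigma$, because $\|d_y\tilde u_0\|_{L^2}\lesssim\|d_yu_0\|_{L^2}+|y|\|\jp xu_0\|_{L^2}$ for $|y|\le1$. Hence $\tilde u_0\in\F$, and the preceding construction gives a semi-Strichartz solution $\tilde u$. By the pseudoconformal symmetry of \eqref{eq:DS} and uniqueness,
\[
u(t,x)=\frac{e^{i|x|^2/4(1+t)}}{1+t}\,\tilde u\Big(\frac t{1+t},\frac x{1+t}\Big).
\]
The singular points of $\tilde u$ before time $1$ correspond to the points of $\B$, with the same masses.

Let $\B_\infty$ be the set of singular points of $\tilde u$ at time $1$, with their masses $m_v$. The same transformation takes the free wave $e^{i(t'-1)\Delta}\tilde u(1)$ to a free wave $e^{it\Delta}u_+$ of equal mass. This proves \eqref{eq:mass}.

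Finally, this free wave converges strongly to $\tilde u(1)$ as $t'\to1$. For $t'=t/(1+t)$, the transformation maps the ball $|x'-v|\le A\sqrt{1-t'}$ to the ball $|x-(1+t)v|\le A\sqrt{1+t}$. Therefore (iii) follows from assertion (ii) for $\tilde u$ at time $1$, or from strong continuity at that time if $\B_\infty$ is empty. \qed

\begin{thebibliography}{99}
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, 2003.
\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.
\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut, \emph{On the initial value problem for the Davey-Stewartson systems}, Nonlinearity 3 (1990), 475--506.
\bibitem{HJW} A. Hassell, Q. Jia, and X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.
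\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, \emph{Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial Differential Equations 44 (2019), 51--71.
\bibitem{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, 2023.
\bibitem{MR} F. Merle and P. Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. 253 (2005), 675--704.
\bibitem{MR2} F. Merle and P. Rapha\"el, \emph{On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.
\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991), 317--330.
\bibitem{Ri} G. Richards, \emph{Mass concentration for the Davey-Stewartson system}, arXiv:0909.0492.
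\bibitem{Ro} M. Rosenzweig, \emph{Global well-posedness and scattering for the elliptic-elliptic Davey-Stewartson system at $L^2$-critical regularity}, arXiv:1808.01955.
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{SW} E. M. Stein and G. Weiss, \emph{Fractional integrals on $n$-dimensional Euclidean space}, J. Math. Mech. 7 (1958), 503--514.
\bibitem{Str} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985), 558--581.
\bibitem{Tao} T. Tao, \emph{Global existence and uniqueness results for weak solutions of the focusing mass-critical nonlinear Schr\"odinger equation}, Anal. PDE 2 (2009), 61--81.
\bibitem{Ya} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.
\bibitem{FB} \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, preprint, arXiv:2612.14554.
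\bibitem{MD} \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2612.14629.
\end{thebibliography}
\end{document}
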